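\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\discsym}{disc-sym}
\DeclareMathOperator{\strank}{stable-rank}

\begin{document}
\title[Periods of periodic homeomorphisms]{Periods of periodic homeomorphisms and the discrete degree of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57S17, 57S25, 20F10, 20E08}
\keywords{finite group actions, periodic homeomorphisms, discrete degree of symmetry, recursively enumerable sets}

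\begin{abstract}
We determine the sets of integers which occur as the set of orders of the periodic diffeomorphisms of a closed manifold.
They are exactly the non-empty recursively enumerable sets which are closed under taking divisors.
Every such set is realized in every dimension greater than four, by a manifold on which no other finite group acts effectively, not even continuously.

As an application we show that the stable rank of a closed manifold can be smaller than its discrete degree of symmetry.
In fact, the obvious inequality is the only relation between these two invariants.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Mundet i Riera begins his survey \cite{survey} by asking which finite groups act effectively on a given manifold \(M\).
For cyclic groups the answer is a set of integers.
We call \(m\) a \emph{period} of \(M\) if \(M\) has a homeomorphism of order exactly \(m\), and a \emph{smooth period} if it has a diffeomorphism of this order.
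We are interested in the inverse problem:

\begin{question}
\label{q:periods}
Which sets of positive integers are the set of (smooth) periods of a closed manifold?
\end{question}

A manifold with a circle action has all periods.
At the other extreme there are closed manifolds whose only period is \(1\) \cite{CRW,Bloomberg}.
Belolipetsky and Lubotzky \cite{BL} realized every finite group as the isometry group of a closed hyperbolic manifold of any given dimension.
Together with a theorem of Borel \cite{CR} this realizes the set of element orders of every finite group.
The manifolds of Cappell, Weinberger and Yan \cite{CWY} have no circle action, but they have infinitely many periods \cite[Theorem 1.11]{Mundet}.

Call a set \(S\subset\N=\{1,2,\dots\}\) \emph{admissible} if it is non-empty, recursively enumerable and contains all divisors of its elements.
We prove that every admissible set occurs.

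\begin{theorem}[Theorem \ref{thm:main}]
Let \(S\) be admissible and \(n\geq5\).
Then there is a closed connected smooth \(n\)-manifold \(M\) with the following properties.
\begin{enumerate}
\item For every \(m\in S\) the group \(\Z/m\) acts smoothly and freely on \(M\).
\item If a finite group acts continuously and effectively on \(M\), then it is cyclic, its order belongs to \(S\), and it acts freely.
\end{enumerate}
\end{theorem}

So there is a closed five-manifold whose periods are the powers of two, and another one whose periods are \(1\) and the primes congruent to \(1\) modulo \(4\).
There is also a single closed five-manifold for which no algorithm decides whether a given prime is a period.

In the smooth category no other sets occur.
This gives a complete answer to Question \ref{q:periods} for diffeomorphisms:

\begin{theorem}[Corollary \ref{cor:smooth}]
A set \(S\subset \N\) is the set of smooth periods of a closed smooth manifold if and only if it is admissible.
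\end{theorem}

An analogue in group theory is Chiodo's description of the sets of orders of torsion elements in finitely presented groups \cite{Chiodo}.

Our application concerns two measures for the size of the finite abelian groups acting on a closed connected manifold \(X\), see \cite{survey,Mundet}.
The \emph{discrete degree of symmetry} \(\discsym(X)\) is the largest \(k\geq0\) such that \((\Z/r)^k\) acts continuously and effectively on \(X\) for arbitrarily large integers \(r\).
The \emph{stable rank} \(\strank(X)\) is defined in the same way with \(r\) restricted to primes.
Clearly \(\strank(X)\leq\discsym(X)\).
This inequality is recorded in \cite{survey}, but we know of no earlier example in which it is strict.

\begin{theorem}[Theorem \ref{thm:ranks}]
For all integers \(0\leq a\leq b\) there is a closed connected smooth manifold \(X\) without effective circle actions such that \(\strank(X)=a\) and \(\discsym(X)=b\).
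\end{theorem}

Like the manifolds of \cite{CWY}, our manifolds are mapping tori, and the actions are deck transformations of cyclic coverings.
In our case the monodromy slides a hyperbolic connected summand around a loop \(g\).
Every \(m\)-th root of \(g\) gives an action of \(\Z/m\).
We choose the fundamental group in such a way that \(g\) has a prescribed set of roots and that all finite symmetries are accounted for by these roots.

The manifolds are constructed in section \ref{sec:slide} and the groups in section \ref{sec:roots}.
In section \ref{sec:out} we compute the outer automorphism group of the fundamental group.
In section \ref{sec:actions} we use this computation to determine the finite groups which act.
In section \ref{sec:re} we show that the set of smooth periods is always admissible.
The stable rank is discussed in section \ref{sec:ranks}.

We write \(C_G(g)\) for the centralizer of \(g\) in \(G\).
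A group is called \emph{complete} if its center is trivial and all its automorphisms are inner.

\section{Sliding a connected summand around a loop}
\label{sec:slide}

We begin with the construction of our manifolds.
Let \(n\geq 5\), and let \(Y\) and \(Z\) be closed connected smooth manifolds of dimension \(n-1\).
Put \(G=\pi_1(Y)\) and \(H=\pi_1(Z)\).
We assume that \(Y\) is spin and give it a Riemannian metric.
We also fix an embedded disc \(D=D^{n-1}\subset Z\).

Let \(\Fr(Y)\) be the bundle of oriented orthonormal frames, and let \(\ell:S^1=\R/\Z\rightarrow\Fr(Y)\) be a smooth loop.
After a fixed rescaling, the exponential map turns the frame \(\ell(\theta)\) into an embedding \(e_\theta:D\rightarrow Y\).
So we get an embedding
\begin{equation*}
  E_\ell:D\times S^1\rightarrow Y\times S^1,\qquad E_\ell(x,\theta)=(e_\theta(x),\theta).
\end{equation*}
We set
\begin{equation*}
  M(\ell)=\bigl(Y\times S^1-E_\ell(\mathring D\times S^1)\bigr)\cup_{E_\ell|_{\partial D\times S^1}}\bigl((Z-\mathring D)\times S^1\bigr).
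\end{equation*}
This is a closed connected smooth \(n\)-manifold which fibers over \(S^1\).
For a constant loop it is the equivariant sum of two circle actions along a principal orbit.
Such sums were used in \cite{Wiemeler} to prescribe the fundamental groups of torus manifolds.

Homotopic loops give isotopic embeddings.
Hence the diffeomorphism type of \(M(\ell)\) depends only on the homotopy class of \(\ell\).

A spin structure is a homomorphism \(\pi_1(\Fr(Y))\rightarrow\Z/2\) which is non-trivial on the fundamental group of the fiber.
Its kernel projects isomorphically onto \(G\).
So it defines a homomorphism \(\sigma:G\rightarrow\pi_1(\Fr(Y))\) which splits the projection.
For \(g\in G\) we write \(M(Y,Z,g)=M(\ell)\), where \(\ell\) represents \(\sigma(g)\).

\begin{lemma}
\label{lem:cover}
If \(g\) is an \(m\)-th power in \(G\), then \(\Z/m\) acts smoothly and freely on \(M(Y,Z,g)\).
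\end{lemma}
\begin{proof}
Let \(g=u^m\) and let \(\ell\) represent \(\sigma(u)\).
Pull back the bundle \(M(\ell)\rightarrow S^1\) along \(\theta\mapsto m\theta\).
The result is \(M(\ell_m)\), where \(\ell_m(\theta)=\ell(m\theta)\).
The loop \(\ell_m\) represents \(\sigma(u)^m=\sigma(g)\).
So \(M(Y,Z,g)\) is a regular covering of \(M(\ell)\) with deck group \(\Z/m\).
\end{proof}

\begin{lemma}
\label{lem:pi1}
Let \(M=M(Y,Z,g)\).
\begin{enumerate}
\item The fundamental group of \(M\) is the amalgamated product
\begin{equation}
\label{eq:pi}
  \pi=(G\times\langle t\rangle)*_{gt=s}(H\times\langle s\rangle),
\end{equation}
where \(\langle t\rangle\) and \(\langle s\rangle\) are infinite cyclic.
\item There is a map \(f:M\rightarrow Z\times S^1\) which is surjective on fundamental groups, is a homeomorphism over \((Z-D)\times S^1\), and satisfies \(w_1(M)=f^*w_1(Z\times S^1)\).
\end{enumerate}
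\end{lemma}
\begin{proof}
The cores of the two removed tubes have codimension at least four.
So their removal does not change the fundamental groups.
The two pieces are glued along \(S^{n-2}\times S^1\), and the circle factor represents \(gt\) on one side and \(s\) on the other.
Now (1) follows from the Seifert--van Kampen theorem.

Let \(f\) be the inclusion on \((Z-\mathring D)\times S^1\).
Because \(D\) is contractible, we can extend \(f\) over the other piece as a map to \(D\times S^1\) which commutes with the projections to \(S^1\).
The induced homomorphism is the identity on \(H\times\langle s\rangle\), kills \(G\) and sends \(t\) to \(s\).
The homomorphisms \(w_1(M)\) and \(f^*w_1(Z\times S^1)\) from \(\pi\) to \(\Z/2\) agree on \(H\times\langle s\rangle\), and both vanish on \(G\times\langle t\rangle\).
Hence they are equal.
\end{proof}

\section{Finitely presented groups with prescribed roots}
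\label{sec:roots}

The algebraic input for the construction is the next theorem.

\begin{theorem}
\label{thm:group}
Let \(S\) be admissible.
Then there are a finitely presented group \(G\) and an element \(g\in G\) with the following properties.
\begin{enumerate}
\item \(G\) is complete, is generated by two elements of finite order, and contains \(\Z^2\).
\item \(g\) has infinite order and is not conjugate to \(g^{-1}\). The group \(C_G(g)\) is torsion-free.
\item \(g\) is an \(m\)-th power in \(G\) if and only if \(m\in S\).
\end{enumerate}
\end{theorem}

We obtain \(G\) at the end of a chain of embeddings \(K\subset P\subset G\).
The first two groups are provided by the following two lemmas.
We use without further comment that an element of finite order in an amalgamated product or an HNN extension is conjugate into a vertex group \cite{Serre}.

\begin{lemma}
\label{lem:K}
There is a finitely generated, recursively presented, torsion-free group \(K\) which contains \(\Z^2\) and has a central element \(g\neq1\) such that \(g\) is an \(m\)-th power in \(K\) if and only if \(m\in S\).
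\end{lemma}
\begin{proof}
Let \(m_1,m_2,\dots\) be a computable sequence whose set of values is \(S\).
Put
\begin{equation*}
  K_0=\langle g,h_1,h_2,\dots\mid h_i^{m_i}=g\rangle,\qquad K_1=K_0*_{\langle g\rangle}\bigl(\langle g\rangle\times F(a,b)\bigr),
\end{equation*}
where \(F(a,b)\) is the free group on \(a\) and \(b\).
The group \(K_0\) is an amalgam of infinite cyclic groups along \(\langle g\rangle\).
Hence \(K_1\) is torsion-free, and \(g\) is a non-trivial central element of \(K_1\).
Moreover, \(K_1/\langle g\rangle\) is the free product of \(F(a,b)\) and the groups \(\Z/m_i\).

Next we apply the embedding of Higman, Neumann and Neumann \cite[Chapter IV.3]{LS}, keeping \(g\) central.
Put \(h_0=1\) and, for \(i\geq0\),
\begin{equation*}
  u_i=b^{-i}ab^i,\qquad v_i=h_ia^{-i}ba^i.
\end{equation*}
The retraction \(K_1\rightarrow F(a,b)\) which kills \(K_0\) maps each of the families \((u_i)\) and \((v_i)\) to a basis of a free subgroup.
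So \(\langle g,u_0,u_1,\dots\rangle\) and \(\langle g,v_0,v_1,\dots\rangle\) are direct products of \(\langle g\rangle\) with the free groups on these families.
Therefore we can form the HNN extension
\begin{equation*}
  K=\langle K_1,z\mid z^{-1}gz=g,\ z^{-1}u_iz=v_i\ (i\geq0)\rangle.
\end{equation*}
It is torsion-free, contains \(\langle g,a\rangle\cong\Z^2\), and has \(g\) in its center.
By eliminating \(b\) and the \(h_i\) we get a recursive presentation with generators \(g,a,z\).

If \(m=m_i\), then \(g=h_i^m\).
Conversely, let \(g=k^m\) with \(k\in K\), and let \(d\) be the order of the image of \(k\) in \(K/\langle g\rangle\).
Then \(d\) divides \(m\), and \(k^d=g^j\) for some \(j\in\Z\).
Hence \(g=g^{jm/d}\), which forces \(d=m\).
The group \(K/\langle g\rangle\) is an HNN extension of \(K_1/\langle g\rangle\).
So the order of each of its torsion elements divides one of the \(m_i\).
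Since \(S\) is closed under divisors, we get \(m\in S\).
\end{proof}

\begin{lemma}
\label{lem:P}
The group \(K\) embeds in a finitely presented torsion-free group \(P\) in which \(g\) is not conjugate to \(g^{-1}\) and is an \(m\)-th power only for \(m\in S\).
\end{lemma}
\begin{proof}
We use Higman's embedding theorem \cite{Higman} in the following form: a finitely generated, recursively presented, torsion-free group embeds in a finitely presented torsion-free group \cite[Theorem 2.2]{Chiodo}.
An arbitrary embedding may create new roots.
We avoid this by means of Higman's rope trick, see \cite[Chapter IV.7]{LS}.

Write \(K=F/R\), where \(F\) is free on \(x_1,\dots,x_k\).
Let \(F'\) be a copy of \(F\) with basis \(x_1',\dots,x_k'\), and let \(L=F*_RF'\) be the double of \(F\) along \(R\).
Then \(L\) is finitely generated, recursively presented and torsion-free.
So it is a subgroup of a finitely presented torsion-free group \(Q\).
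Let \(\phi:L\rightarrow K\) be the homomorphism which is the projection on \(F\) and is trivial on \(F'\).
We define \(P\) as the HNN extension
\begin{equation*}
  P=\langle Q\times K,\tau\mid \tau^{-1}(l,1)\tau=(l,\phi(l))\ (l\in L)\rangle.
\end{equation*}
This group is torsion-free.

Let \(\bar x_i=\phi(x_i)\).
Consider the finitely many relations of \(Q\), the relations which make the \(\bar x_i\) commute with the generators of \(Q\), and the relations
\begin{equation*}
  \tau^{-1}x_i\tau=x_i\bar x_i,\qquad\tau^{-1}x_i'\tau=x_i'.
\end{equation*}
For \(r\in R\) we have \(r(x)=r(x')\) in \(Q\).
Conjugation by \(\tau\) gives \(r(x)r(\bar x)=r(x')\), and hence \(r(\bar x)=1\).
So the relations of \(K\) follow from those listed, and \(P\) is finitely presented.

The two associated subgroups meet \(\{1\}\times K\) trivially, and \(g\) is central in \(Q\times K\).
Hence \(g\) fixes exactly one vertex of the Bass--Serre tree of \(P\), the one with stabilizer \(Q\times K\).
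Therefore every element which conjugates \(g\) to \(g^{\pm1}\) lies in \(Q\times K\).
In particular, \(g\) is not conjugate to \(g^{-1}\).
An \(m\)-th root of \(g\) commutes with \(g\), so it lies in \(Q\times K\).
Its second coordinate is an \(m\)-th root of \(g\) in \(K\).
Hence \(m\in S\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
We use the embedding of Miller and Schupp \cite{MS}, see also \cite[Theorem V.10.4]{LS} and its proof.
Given a finitely presented group \(P\), they construct a quotient \(G\) of a free product \(P*C*C'\), with \(C\) and \(C'\) finite cyclic, such that the following holds:
\begin{itemize}
\item \(G\) is obtained by adding finitely many relators which satisfy the small cancellation condition \(C'(1/6)\) over the free product. In particular, the three factors embed in \(G\).
\item \(G\) is generated by \(C\) and \(C'\), and \(G\) is complete.
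\end{itemize}
We apply this to the group \(P\) of Lemma \ref{lem:P}.
Then \(G\) is finitely presented and (1) holds.

A quotient of a free product by finitely many \(C'(1/6)\) relators is hyperbolic relative to the factors \cite[Introduction]{Osin}.
Therefore \(P\cap wPw^{-1}\) is finite for all \(w\in G-P\) \cite[Proposition 2.36]{Osin}.
Since \(g\in P\) has infinite order, every element of \(G\) which conjugates \(g\) to \(g^{\pm1}\) lies in \(P\).
In particular, \(C_G(g)\) and all roots of \(g\) are contained in \(P\).
So (2) and (3) follow from Lemmas \ref{lem:K} and \ref{lem:P}.
\end{proof}

\section{Automorphisms of the fundamental group}
\label{sec:out}

From now on \(G\) and \(g\) are as in Theorem \ref{thm:group}.
For \(Z\) we take a closed connected hyperbolic manifold of dimension \(n-1\) whose isometry group is trivial.
Such manifolds exist by \cite[Theorem 1.1]{BL}.
We do not need \(Z\) to be orientable.
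The group \(H=\pi_1(Z)\) is torsion-free and has trivial center.
By Mostow rigidity, \(\Out(H)=1\).

Let \(\pi\) be the group \eqref{eq:pi}.
We write
\begin{equation*}
  A=G\times\langle t\rangle,\qquad B=H\times\langle s\rangle.
\end{equation*}
The element \(t\) commutes with \(G\), and \(tht^{-1}=g^{-1}hg\) for \(h\in H\).
These formulas define an automorphism of \(G*H\).
Hence \(\pi=(G*H)\rtimes\langle t\rangle\).
We denote by \(\delta:\pi\rightarrow\Z\) the homomorphism with kernel \(G*H\) and \(\delta(t)=\delta(s)=1\).

Let \(\mathcal D\) be the group of those automorphisms of \(B\) which fix \(s\).
It is an extension of \(\Aut(H)\cong H\) by \(\Hom(H,\Z)\), so it is torsion-free.
An element \(u\in C_G(g)\) commutes with \(s=gt\).
Therefore, for \(\beta\in\mathcal D\), there is an endomorphism \(\alpha_{u,\beta}\) of \(\pi\) with
\begin{equation*}
  \alpha_{u,\beta}|_A=\id,\qquad \alpha_{u,\beta}(b)=u^{-1}\beta(b)u\quad\text{for }b\in B.
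\end{equation*}
We have \(\alpha_{u,\beta}\circ\alpha_{u',\beta'}=\alpha_{uu',\beta\beta'}\).
So we get a homomorphism \(C_G(g)\times\mathcal D\rightarrow\Aut(\pi)\).
Note that \(\alpha_{g,\id}\) is conjugation by \(t\).

\begin{theorem}
\label{thm:out}
The group \(\pi\) has trivial center and is not a direct product of two non-trivial groups.
The map \((u,\beta)\mapsto\alpha_{u,\beta}\) induces an isomorphism
\begin{equation*}
  C_G(g)/\langle g\rangle\times\mathcal D\cong\Out(\pi).
\end{equation*}
\end{theorem}

The proof uses the Bass--Serre tree \(\mathcal T\) of \eqref{eq:pi}.
Its vertex stabilizers are the conjugates of \(A\) and \(B\), and its edge stabilizers are infinite cyclic.
So a subgroup which is neither trivial nor infinite cyclic fixes at most one vertex.
If it fixes a vertex, then its normalizer fixes this vertex too.
In particular, the normalizer of \(G\) is \(A\), and the normalizer of \(B\) is \(B\).
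Because \(G\) has trivial center, the centralizer of \(G\) in \(\pi\) is \(\langle t\rangle\).

\begin{lemma}
\label{lem:vertex}
Every automorphism \(\alpha\) of \(\pi\) maps each of \(G\), \(A\) and \(B\) onto one of its conjugates.
\end{lemma}
\begin{proof}
We start with a general observation.
Let \(U\) be \(G\) or \(B\), and suppose that every automorphism maps \(U\) \emph{into} a conjugate of \(U\).
We claim that every automorphism \(\alpha\) then maps \(U\) \emph{onto} a conjugate.
We may assume that \(\alpha(U)\subset U\).
There is a \(w\in\pi\) with \(\alpha^{-1}(U)\subset wUw^{-1}\).
With \(w'=\alpha(w)\) we get
\begin{equation*}
  U\subset w'\alpha(U)w'^{-1}\subset w'Uw'^{-1}.
\end{equation*}
The group \(U\) fixes just one vertex and is normal in the stabilizer of this vertex.
So \(w'\) fixes this vertex and normalizes \(U\).
Hence \(\alpha(U)=U\), as claimed.

Let \(x\) and \(y\) be generators of \(G\) of finite order.
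Each of \(\alpha(x)\) and \(\alpha(y)\) fixes a vertex of \(\mathcal T\), and no non-trivial power of either element fixes an edge.
If the two vertices were different, then the ping-pong lemma would show that \(\alpha(G)\) is the free product of two finite cyclic groups.
This is impossible because \(G\) contains \(\Z^2\).
So \(\alpha(G)\) fixes a vertex.
Since \(B\) is torsion-free, \(\alpha(G)\) lies in a conjugate of \(A\).
Being generated by torsion elements, it lies in a conjugate of \(G\).
By the observation above, \(\alpha(G)\) is conjugate to \(G\).
By passing to normalizers we see that \(\alpha(A)\) is conjugate to \(A\).

Now let \(H\) act on \(\mathcal T\) through \(\alpha\).
With coefficients in \(\Z/2\) there is an exact sequence
\begin{equation*}
  \bigoplus_vH_{n-1}(H_v)\rightarrow H_{n-1}(H)\rightarrow\bigoplus_eH_{n-2}(H_e),
\end{equation*}
where \(v\) and \(e\) run through representatives of the orbits of vertices and edges.
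The middle term is non-zero.
The right hand term vanishes because the groups \(H_e\) are trivial or infinite cyclic.
A subgroup of infinite index in \(H\) is the fundamental group of a non-compact aspherical \((n-1)\)-manifold, so its homology in degree \(n-1\) vanishes.
Hence some \(H_v\) has finite index.
So \(\alpha(H)\) has a finite orbit and therefore fixes a vertex.
This vertex is also fixed by \(\alpha(B)\), which normalizes \(\alpha(H)\).

If \(\alpha(B)\) were contained in a conjugate of \(A\), then \(\pi=\langle\alpha(A),\alpha(B)\rangle\) would be the normal closure of \(A\).
But the quotient of \(\pi\) by this normal closure is \(H\neq1\).
So \(\alpha(B)\) lies in a conjugate of \(B\).
The observation above completes the proof.
\end{proof}

\begin{lemma}
\label{lem:free}
Let \(v\in G*H\).
If \(G\) and \(vHv^{-1}\) generate \(G*H\), then \(v=\gamma\eta\) with \(\gamma\in G\) and \(\eta\in H\).
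\end{lemma}
\begin{proof}
Write \(v=\gamma w\eta\), where \(\gamma\in G\), \(\eta\in H\), and \(w\) is either empty or a reduced word which begins in \(H\) and ends in \(G\).
Then \(G\) and \(wHw^{-1}\) generate \(G*H\).
Suppose that \(w\) is not empty.
For \(1\neq h\in H\) the word \(whw^{-1}\) is reduced, has length at least five, and begins and ends in \(H\).
So there is no cancellation in an alternating product of such words and non-trivial elements of \(G\).
Hence the group generated by \(G\) and \(wHw^{-1}\) contains no non-trivial element of \(H\).
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:out}]
Suppose that \(\alpha_{u,\beta}=\id\).
Then \(u\) normalizes \(B\), so \(u\in G\cap B=1\) and \(\beta=\id\).
Hence \(C_G(g)\times\mathcal D\) embeds in \(\Aut(\pi)\).

An inner automorphism which is the identity on \(G\) is conjugation by some \(t^k\), that is \(\alpha_{g^k,\id}\).
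It is non-trivial for \(k\neq0\), because \(g\) has infinite order.
This shows that the center of \(\pi\) is trivial and that \(C_G(g)/\langle g\rangle\times\mathcal D\) embeds in \(\Out(\pi)\).

For the proof of surjectivity let \(\alpha\in\Aut(\pi)\).
By Lemma \ref{lem:vertex} and the completeness of \(G\), we may assume after composition with an inner automorphism that \(\alpha|_G=\id\).
Then \(\alpha\) preserves the centralizer \(\langle t\rangle\) of \(G\), so \(\alpha(t)=t^\epsilon\) with \(\epsilon=\pm1\).
By Lemma \ref{lem:vertex}, \(\alpha(B)=vBv^{-1}\) for some \(v\in\pi\).
The center of \(B\) is \(\langle s\rangle\).
Therefore
\begin{equation*}
  gt^\epsilon=\alpha(s)=vs^{\epsilon'}v^{-1},\qquad\epsilon'=\pm1.
\end{equation*}
We apply the retraction \(\pi\rightarrow A\) which kills \(H\) to this equation.
It follows that \(\epsilon'=\epsilon\) and that \(g\) is conjugate to \(g^\epsilon\) in \(G\).
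Hence \(\epsilon=1\).
So \(\alpha|_A=\id\), and \(v\) commutes with \(s\).

Now \(\beta(b)=v^{-1}\alpha(b)v\) defines an element \(\beta\in\mathcal D\).
The automorphism \(\alpha'=\alpha\circ\alpha_{1,\beta}^{-1}\) is the identity on \(A\) and is conjugation by \(v\) on \(B\).
After multiplying \(v\) by a power of \(s\), we may assume that \(v\in G*H\).
Since \(\delta\circ\alpha'=\delta\), the map \(\alpha'\) restricts to an automorphism of \(G*H\).
So Lemma \ref{lem:free} gives \(v=\gamma\eta\) with \(\gamma\in G\) and \(\eta\in H\).
Both \(v\) and \(\eta\) commute with \(s\).
Hence \(\gamma\in C_G(g)\).
Therefore \(\alpha'=\alpha_{\gamma^{-1},\beta'}\), where \(\beta'\) is conjugation by \(\eta\).
This proves surjectivity.

Finally, suppose that \(\pi=\pi'\times\pi''\).
In a direct product every centralizer is the product of its intersections with the factors.
So the centralizer \(\langle t\rangle\) of \(G\) lies in one factor, say in \(\pi'\).
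Then \(\pi''\) commutes with \(t\).
Since \(g\neq1\), the element \(t\) is not conjugate in \(A\) to a power of \(s\).
So \(t\) fixes only the vertex with stabilizer \(A\), and we get \(\pi''\subset A\).
As \(\pi''\) is normal, it fixes all vertices in the orbit of this vertex.
In particular it fixes an edge, so it is cyclic.
But a cyclic direct factor is central.
Hence \(\pi''=1\).
\end{proof}

\begin{corollary}
\label{cor:finite}
Let \(\Phi\) be a finite subgroup of \(\Out(\pi)\) of order \(m\).
Then \(\Phi\) is generated by the class of \(\alpha_{u,\id}\) for some \(u\in G\) with \(u^m=g\).
In particular, \(\Phi\) is cyclic and \(m\in S\).
\end{corollary}
\begin{proof}
Because \(\mathcal D\) is torsion-free, \(\Phi\) is contained in \(C_G(g)/\langle g\rangle\).
Its preimage in \(C_G(g)\) is torsion-free and contains \(\langle g\rangle\) with index \(m\).
A torsion-free group with an infinite cyclic subgroup of finite index is infinite cyclic.
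So the preimage has a generator \(u\) with \(u^m=g\).
By Theorem \ref{thm:group}, we have \(m\in S\).
\end{proof}

\section{Manifolds with prescribed periods}
\label{sec:actions}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
Let \(S\) be admissible and \(n\geq5\).
Then there is a closed connected smooth \(n\)-manifold \(M\) with the following properties.
\begin{enumerate}
\item For every \(m\in S\) the group \(\Z/m\) acts smoothly and freely on \(M\).
\item If a finite group acts continuously and effectively on \(M\), then it is cyclic, its order belongs to \(S\), and it acts freely.
\end{enumerate}
\end{theorem}

We need to know that finite group actions are detected by the fundamental group.
For aspherical manifolds this is Borel's theorem \cite{CR}.
It was extended to manifolds which map with degree one to an aspherical manifold in \cite{DS,GLO}.
We include a proof of the version which we use, because our manifolds need not be orientable.

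\begin{lemma}
\label{lem:borel}
Let \(f:X\rightarrow V\) be a map between closed connected manifolds of the same dimension \(d\).
Assume that \(\pi_1(X)\) has trivial center and that \(V\) has a Riemannian metric of non-positive curvature.
Assume also that there is a connected orientable finite covering \(\hat V\) of \(V\) whose pull-back \(\hat X\) is connected and orientable, such that \(\hat f:\hat X\rightarrow\hat V\) has degree \(\pm1\).

If a finite group \(\Phi\) acts continuously and effectively on \(X\), then the induced homomorphism \(\Phi\rightarrow\Out(\pi_1(X))\) is injective.
\end{lemma}
\begin{proof}
Suppose that the kernel contains an element \(c\) of prime order \(p\).
The lifts of the powers of \(c\) to the universal covering \(\tilde X\) form an extension of \(\Z/p\) by \(\pi_1(X)\).
Since \(c\) induces an inner automorphism and the center of \(\pi_1(X)\) is trivial, this extension is a direct product.
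So \(c\) has a lift \(\tilde c\) of order \(p\) which commutes with all deck transformations.
It descends to a homeomorphism \(\hat c\) of \(\hat X\) of order \(p\).

Let \(\tilde f:\tilde X\rightarrow\tilde V\) be a lift of \(f\) to the universal coverings.
Send \(x\in\tilde X\) to the center of mass of the points \(\tilde f(\tilde c^{\,i}x)\), \(0\leq i<p\).
This defines a continuous \(\tilde c\)-invariant map which is equivariant with respect to \(f_*\).
The geodesic homotopy from \(\tilde f\) to this map is also equivariant.
Hence \(\hat f\) is homotopic to a map \(f'\) with \(f'\circ\hat c=f'\).
As the degree of \(f'\) is not zero, \(\hat c\) preserves the orientation.

By Newman's theorem \cite[Chapter III.9]{Bredon}, the fixed point set \(F\) of \(\hat c\) has no interior points.
So its covering dimension is less than \(d\).
Therefore \(f'|_F\) is homotopic to a map which is not surjective \cite[Chapters IV and VI]{HW}.
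By Borsuk's homotopy extension theorem, this homotopy extends over the orbit space of \(\hat c\).
So we may assume that there is an open ball \(U\subset\hat V\) which does not meet \(f'(F)\).

The proper map \(f'^{-1}(U)\rightarrow U\) then factors through the \(p\)-fold covering of oriented manifolds \(f'^{-1}(U)\rightarrow f'^{-1}(U)/\langle\hat c\rangle\).
Hence the degree of \(f'\) is divisible by \(p\).
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(G\), \(g\) and \(Z\) be as in section \ref{sec:out}.
Embed a finite two-dimensional complex with fundamental group \(G\) in \(\R^n\), and let \(Y\) be the boundary of a smooth regular neighborhood.
The complex has codimension at least three.
So \(Y\) is connected and \(\pi_1(Y)=G\).
As a hypersurface in \(\R^n\), the manifold \(Y\) is spin.
We put \(M=M(Y,Z,g)\).
Then (1) follows from Theorem \ref{thm:group} and Lemma \ref{lem:cover}.

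Let \(V=Z\times S^1\).
Let \(\hat V\) be \(V\) if \(Z\) is orientable, and the orientation covering of \(V\) otherwise.
By Lemma \ref{lem:pi1} and Theorem \ref{thm:out}, the map \(f:M\rightarrow V\) satisfies the assumptions of Lemma \ref{lem:borel}.
So a finite group \(\Phi\) which acts effectively on \(M\) embeds in \(\Out(\pi)\).
By Corollary \ref{cor:finite}, it is cyclic of some order \(m\in S\), and its image is generated by the class of \(\alpha=\alpha_{u,\id}\), where \(u^m=g\).

It remains to show that the action is free.
Let \(\Gamma\) be the group of all lifts of elements of \(\Phi\) to the universal covering of \(M\).
Conjugation embeds \(\Gamma\) in \(\Aut(\pi)\), with image generated by \(\alpha\) and the inner automorphisms.
We have \(\delta\circ\alpha=\delta\), and \(\alpha^m\) is conjugation by \(t\).
Hence \(\delta\) extends to a homomorphism \(\Gamma\rightarrow\frac1m\Z\) with \(\alpha\mapsto\frac1m\).
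It induces an isomorphism \(\Gamma/\pi\rightarrow(\frac1m\Z)/\Z\).
Therefore all torsion elements of \(\Gamma\) lie in \(\pi\).
If an element of \(\Phi\) has a fixed point, then it has a lift with a fixed point, and this lift has finite order.
So the lift lies in \(\pi\), and the element is trivial.
\end{proof}

\begin{corollary}
For every recursively enumerable set of primes there is a closed five-manifold on which \(\Z/p\) acts effectively exactly for the primes \(p\) in this set.
\end{corollary}
\begin{proof}
Adding \(1\) to the set makes it admissible.
\end{proof}

\section{The smooth periods of a closed manifold}
\label{sec:re}

Here we show that the assumption on \(S\) in Theorem \ref{thm:main} cannot be weakened.

\begin{theorem}
\label{thm:re}
The set of smooth periods of a closed smooth manifold \(M\) is admissible.
\end{theorem}
\begin{proof}
The set contains \(1\) and is closed under divisors.
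We show that it is recursively enumerable.
We may assume that \(\dim M\geq1\).

By Nash's theorem \cite[Chapter 14]{BCR} we may take \(M\) to be a compact Nash submanifold of some \(\R^q\).
By the Nash triviality theorem of Coste and Shiota \cite{CS}, we may assume that \(M\) is defined by a formula whose coefficients are real algebraic numbers.

We claim that \(m\) is a smooth period if and only if \(M\) has a semialgebraic \(C^1\)-diffeomorphism of order \(m\).
For a finite group \(\Phi\), every closed smooth \(\Phi\)-manifold of positive dimension has an affine Nash \(\Phi\)-structure, which is unique up to equivariant Nash diffeomorphism \cite{Kawakami}.
The existence statement for \(\Phi=\Z/m\) and the uniqueness statement for the trivial group show that every smooth period is the order of a Nash diffeomorphism of \(M\).
Conversely, a \(C^1\)-action of a finite group on a closed manifold is \(C^1\)-equivalent to a smooth action \cite{Palais}, and \(C^1\)-diffeomorphic smooth manifolds are diffeomorphic.
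This proves the claim.

Fix \(m\) and \(k\).
Consider the statement that \(M\) has a \(C^1\)-diffeomorphism of order \(m\) whose graph is a Boolean combination of at most \(k\) polynomial inequalities of degree at most \(k\).
This is a first-order sentence about the real numbers with algebraic parameters, and it can be written down from \(m\) and \(k\).
By Tarski's theorem its truth can be decided.
Running through all pairs \((m,k)\) enumerates the smooth periods.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:re} together give the following.

\begin{corollary}
\label{cor:smooth}
A set \(S\subset \N\) is the set of smooth periods of a closed smooth manifold if and only if it is admissible.
\end{corollary}

\begin{remark}
The proof of Theorem \ref{thm:re} does not apply to wild homeomorphisms.
So for continuous actions we have shown only that admissibility is sufficient.
We also do not know which sets of periods occur in dimension four.
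\end{remark}

\section{The stable rank and the discrete degree of symmetry}
\label{sec:ranks}

If \(S\) is the set of powers of two, then the manifold of Theorem \ref{thm:main} has stable rank zero and discrete degree of symmetry one.
By taking products we obtain all other pairs of values.

\begin{theorem}
\label{thm:ranks}
For all integers \(0\leq a\leq b\) there is a closed connected smooth manifold \(X\) without effective circle actions such that \(\strank(X)=a\) and \(\discsym(X)=b\).
\end{theorem}

This is a consequence of the next lemma.

\begin{lemma}
\label{lem:product}
Let \(M_1,\dots,M_b\) be the manifolds constructed in the proof of Theorem \ref{thm:main} for admissible sets \(S_1,\dots,S_b\).
Let \(X=M_1\times\dots\times M_b\).
Then \(X\) has no effective circle action.
Every finite group which acts continuously and effectively on \(X\) has a subgroup of index at most \(b!\) which embeds in \(\Z/m_1\times\dots\times\Z/m_b\) for some \(m_i\in S_i\).
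\end{lemma}
\begin{proof}
Let \(\Pi_i=\pi_1(M_i)\) and \(\Pi=\Pi_1\times\dots\times\Pi_b\).
The product of the maps from Lemma \ref{lem:pi1} satisfies the assumptions of Lemma \ref{lem:borel}.
So every finite group \(\Phi\) which acts effectively on \(X\) embeds in \(\Out(\Pi)\).
A circle acts trivially on \(\Pi\) up to inner automorphisms.
Hence it cannot act effectively.

Suppose that \(\Pi=\Pi'\times\Pi''\).
Since the center of \(\Pi\) is trivial, \(\Pi'\) and \(\Pi''\) are the centralizers of each other.
So each of them is the product of its intersections with the \(\Pi_i\).
Hence \(\Pi_i=(\Pi_i\cap\Pi')\times(\Pi_i\cap\Pi'')\).
By Theorem \ref{thm:out}, \(\Pi_i\) lies in \(\Pi'\) or in \(\Pi''\).
It follows that the \(\Pi_i\) are the only non-trivial indecomposable direct factors of \(\Pi\).
So every automorphism permutes them.

The subgroup of \(\Phi\) which induces the trivial permutation has index at most \(b!\) and embeds in \(\Out(\Pi_1)\times\dots\times\Out(\Pi_b)\).
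By Corollary \ref{cor:finite}, its image in the \(i\)-th factor is cyclic of some order \(m_i\in S_i\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ranks}]
For \(b=0\) we take the manifold of Theorem \ref{thm:main} with \(S=\{1\}\).
Now let \(b\geq1\).
We apply Lemma \ref{lem:product} with \(S_i=\N\) for \(i\leq a\) and with \(S_i=\{2^j;\ j\geq0\}\) for \(i>a\).
The product actions show that \((\Z/2^j)^b\) acts effectively on \(X\) for all \(j\), and that \((\Z/p)^a\) acts effectively for all primes \(p\).

Conversely, suppose that \((\Z/r)^k\) acts effectively on \(X\).
A subgroup of a product of \(b\) cyclic groups is generated by \(b\) elements.
So the subgroup provided by Lemma \ref{lem:product} has at most \(r^b\) elements, and we get \(r^k\leq b!\,r^b\).
If \(r\) is an odd prime, then this subgroup has trivial image in the last \(b-a\) factors, and we get \(r^k\leq b!\,r^a\).
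For \(r>b!\) these inequalities give \(k\leq b\) and \(k\leq a\), respectively.
Hence \(\discsym(X)=b\) and \(\strank(X)=a\).
\end{proof}

\end{document}
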